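\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Set packing, claw-free graphs and twisted products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is NP-hard to approximate $k$-dimensional matching, and hence $k$-set packing, within a factor $\Omega(k)$. This is the optimal order, and it was known only under randomized reductions. We replace the random step by a variant of Kun's twisted product. We also give a deterministic $(\frac14+o(1))k$-approximation algorithm for weighted $k$-set packing and for weighted independent sets in $(k+1)$-claw-free graphs. The earlier leading constants were $\frac13$ without weights and about $\frac12$ with weights. For claw-free graphs the constant $\frac14$ is optimal unless $NP\subseteq BPP$.
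\end{abstract}

\maketitle

\section{Introduction}

Finding many disjoint members in a family of $k$-element sets is one of the basic problems of combinatorial optimization. It is called $k$-set packing, and its $k$-partite case is called $k$-dimensional matching. Both are special cases of the independent set problem in $(k+1)$-claw-free graphs. The greedy algorithm has approximation ratio $k$. Hurkens and Schrijver \cite{HS} reached $k/2+\eps$ by local search. Ratios $k/3+O(1)$ were obtained in quasi-polynomial time by Halld\'orsson \cite{Ha} and by Cygan, Grandoni and Mastrolilli \cite{CGM}, and for set packing in polynomial time by Sviridenko and Ward \cite{SW} and by Cygan \cite{Cy}. In the weighted case Berman \cite{Be} reached $(k+1)/2+\eps$ for claw-free graphs, see also Thiery and Ward \cite{TW}. Neuwohner \cite{Ne} brought the leading constant slightly below $\frac12$ for weighted set packing.

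Hazan, Safra and Schwartz \cite{HSS} proved that a ratio $\Omega(k/\log k)$ is NP-hard. Lee, Svensson and Thiery \cite{LST} removed the logarithm under a stronger assumption: no ratio $k/(12+\eps)$ is possible for large $k$ unless $NP\subseteq BPP$. (See \cite{MZ2} for a stronger form of the PCP they start from.) Their reduction, like that of Trevisan \cite{Tr}, thins out a constraint satisfaction problem (CSP) at random. To our knowledge $\Omega(k/\log k)$ has remained the best bound under $P\ne NP$. Our first result closes this gap.

\begin{theorem}\label{hard}
\leavevmode
\begin{enumerate}
\item There is a constant $K$ such that the following is NP-hard for every large $k$: given a $k$-partite $k$-uniform hypergraph, distinguish the case when it has a perfect matching from the case when every matching covers at most a $K/k$ fraction of the vertices.
\item For every $k\ge10$ and $1\le\rho<k/9$ it is NP-hard to approximate the independence number of $(k+1)$-claw-free graphs within the factor $\rho$.
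\end{enumerate}
\end{theorem}

So if $P\neq NP$ then the best ratio has order exactly $k$ for $k$-dimensional matching, for $k$-set packing and for the intersection of $k$ matroids.

The next question is the leading constant. For claw-free graphs Lee and Manurangsi \cite{LM} proved the lower bound $(\frac14-o(1))k$, using randomized reductions and the Unique Games Conjecture. The work of Minzer and Zheng \cite{MZ} removes the conjecture. This left a factor of two between the lower bound and the polynomial time algorithms. In their hard instances, and in ours, the natural way to satisfy many constraints is to pick them in stars. We show that stars can be used in every claw-free graph.

\begin{theorem}\label{alg}(Algorithm)
For every large $k$ there is a deterministic polynomial time algorithm that approximates the maximum weight of an independent set in $(k+1)$-claw-free graphs within the factor
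$$\Big(\frac14+O\big((\log k)^{-1/3}\big)\Big)k,$$
and finds such a set. The same holds for weighted $k$-set packing.
\end{theorem}

For large $k$ this improves all the ratios listed above. It also determines the approximability of the claw-free problem asymptotically.

\begin{theorem}\label{threshold}
Assume that $NP\not\subseteq BPP$. Then the best ratio achievable in polynomial time for independent sets in $(k+1)$-claw-free graphs is $(\frac14+o(1))k$, with or without weights.
\end{theorem}

We do not determine the leading constant for set packing itself. The constant $K$ in Theorem~\ref{hard} is not optimized: the gain over \cite{LST} is in the assumption.

The proof of Theorem~\ref{hard} follows an idea of Kun \cite{Kun}, who derandomized another random sparsification of CSP instances, the Sparse Incomparability Lemma. His \emph{twisted product} glues copies of an expander along the input by arbitrary bijections. A solution of the product is decoded by taking a frequent value above every variable, and the analysis only looks at one copy of the expander at a time. We do the same, but we need the degree to drop, while in Kun's product the degrees multiply. So we attach the expanders to the variables, as in the zig-zag product \cite{RVW}, and keep every old constraint as a third variable.

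\begin{theorem}\label{sparse}(Algorithm)
Let $d,t,\Delta$ be positive integers. From every $2$-partite CSP instance ${\bf B}$ with degree at most $\Delta$ and alphabet size $R$ one can construct in polynomial time a $3$-partite $d$-regular instance ${\bf C}$ with alphabet size at most $R^2$ such that
$$\val({\bf B})\le \val({\bf C})\le \frac{3(1+1/t)}{d}+4(11d)^{4t}\val({\bf B}).$$
\end{theorem}

Expanders have been used for degree reduction since Papadimitriou and Yannakakis \cite{PY}. Moshkovitz and Raz \cite{MR} used them to reduce the degree on one side of an instance of small value. The point of Theorem~\ref{sparse} is that every degree is $d$ and the error has order $1/d$. Eigenvalue estimates give errors of order $1/\sqrt d$.

The algorithm of Theorem~\ref{alg} does not use the product. It rounds a linear program; see Chan and Lau \cite{CL} for a relaxation of unweighted set packing with gap at most $(k+1)/2$. We select vertices gradually and increase the weight of the survivors so that its expectation stays constant. This device is known from triangle-free graphs, see Johansson \cite{Jo} and Martinsson and Steiner \cite{MS}. The new step is to select stars of random size.

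Section 2 fixes the notation. We define and analyze the product in Section 3. In Section 4 we find the expanders and prove Theorem~\ref{sparse}. Section 5 contains the proof of Theorem~\ref{hard}, and Section 6 the proofs of Theorems~\ref{alg} and \ref{threshold}.

\section{Notation, basic notions}

A \emph{CSP instance} ${\bf B}$ consists of finitely many variables, a finite alphabet and a nonempty list of constraints. A constraint is a tuple of distinct variables together with a list of allowed tuples of values. Different constraints may have the same variables. The \emph{value} $\val({\bf B})$ is the largest fraction of the constraints satisfied by one assignment. The \emph{degree} $\deg(u)$ of a variable is the number of constraints containing it; we discard variables of degree zero. The degree of the instance is the largest degree, and the instance is \emph{$d$-regular} if every degree is $d$. It is \emph{$r$-partite} if the variables are split into $r$ classes and every constraint is an $r$-tuple whose $i$th variable is in the $i$th class.

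Given a graph $G=(V,E)$, let $N[v]$ consist of $v$ and its neighbors, and let $N[S]=\bigcup_{v\in S}N[v]$. The graph is \emph{$(k+1)$-claw-free} if every independent subset of every $N[v]$ has at most $k$ elements. The intersection graph of a family of sets of size at most $k$ has this property, and its independent sets are the packings. For $z:V\to[0,\infty)$ and $S\subseteq V$ we write $z(S)=\sum_{v\in S}z_v$. A $k$-uniform hypergraph is \emph{$k$-partite} if its vertices are split into $k$ classes and every edge meets every class once.

The parameters $k,d,t,\Delta$ are constants in all statements about running time. NP-hardness always refers to deterministic reductions.

\section{Thin graphs and the twisted product}

We need expanders in which small sets span hardly more edges than a forest.

\begin{definition}
Consider a $d$-regular bipartite multigraph with $n$ \emph{inner} and $n$ \emph{outer} vertices. We call it \emph{$(t,\eta)$-thin} if every set $S$ of at most $\eta n$ vertices spans at most $(1+1/t)|S|$ edges.
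\end{definition}

\begin{definition}
Let ${\bf B}$ be a $2$-partite instance with alphabet $\Sigma$. For every variable $u$ let $A_u$ be a $d$-regular bipartite multigraph with $\deg(u)$ inner and $\deg(u)$ outer vertices. Choose the following bijections arbitrarily.
\begin{enumerate}
\item For every $u$, identify the inner vertices of $A_u$ with the constraints containing $u$.
\item For every constraint $f$ on $(u,v)$, match the $d$ edges of $A_u$ at $f$ with the $d$ edges of $A_v$ at $f$.
\end{enumerate}
The \emph{twisted product} ${\bf C}$ has two kinds of variables: the outer vertices of the graphs $A_u$, with values in $\Sigma$, and the constraints of ${\bf B}$, with values in $\Sigma^2$. Every matched pair of edges $pf\in A_u$, $fq\in A_v$ gives a constraint on $(p,f,q)$. It allows the triples $(a,(a,b),b)$ such that $f$ allows $(a,b)$.
\end{definition}

Every edge of every $A_u$ belongs to exactly one constraint of ${\bf C}$. Hence ${\bf C}$ is $d$-regular. It is also $3$-partite, and its values can be encoded in one alphabet of size $|\Sigma|^2$. The next estimate holds for all choices of the bijections.

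\begin{lemma}\label{decode}
If every $A_u$ is $(t,\eta)$-thin, then
$$\val({\bf B})\le\val({\bf C})\le\frac{3(1+1/t)}{d}+\frac{4}{\eta^2}\val({\bf B}).$$
\end{lemma}

\begin{proof}
Let ${\bf B}$ have $M$ constraints. Then ${\bf C}$ has $3M$ variables and $dM$ constraints. Given an assignment of ${\bf B}$, give the outer vertices of $A_u$ the value of $u$, and give every constraint the pair of values of its variables. This proves the first inequality.

Now fix an assignment of ${\bf C}$. We color the vertices of each $A_u$ by $\Sigma$. An outer vertex gets its value, and an inner vertex gets the coordinate of its value that belongs to $u$. A color is \emph{frequent at $u$} if more than $\eta\deg(u)$ vertices of $A_u$ have it. At most $2/\eta$ colors are frequent at $u$.

Call a constraint $f$ of ${\bf B}$ \emph{active} if it occurs in a satisfied constraint of ${\bf C}$. Let $f$ be active, with variables $(u,v)$ and value $(a,b)$. Then $f$ allows $(a,b)$. We call $f$ \emph{good} if $a$ is frequent at $u$ and $b$ is frequent at $v$. Otherwise we \emph{charge} $f$ to one of $u,v$ at which its color is not frequent.

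Give every variable of ${\bf B}$ a uniformly random frequent color, independently, or any value if it has no frequent color. Every good constraint is satisfied with probability at least $\eta^2/4$. So there are at most $4\eta^{-2}\val({\bf B})M$ good constraints, and each occurs in $d$ constraints of ${\bf C}$.

For a color $a$ that is not frequent at $u$, let $S_{u,a}$ consist of the outer vertices of $A_u$ of color $a$ and the inner vertices of color $a$ that are charged to $u$. Then $|S_{u,a}|\le\eta\deg(u)$, so $S_{u,a}$ spans at most $(1+1/t)|S_{u,a}|$ edges of $A_u$. Consider a satisfied constraint of ${\bf C}$ whose middle variable is charged to $u$. Its edge in $A_u$ is monochromatic, so it is spanned by some $S_{u,a}$, and this edge determines the constraint. The sets $S_{u,a}$ are pairwise disjoint as sets of variables of ${\bf C}$. Hence at most $(1+1/t)3M$ satisfied constraints have a charged middle variable. We add the two counts and divide by $dM$.
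\end{proof}

\section{Construction of thin graphs}

Lemma~\ref{decode} uses the graphs $A_u$ one by one, and they have bounded size. So the standard existence proof is enough.

\begin{lemma}\label{thin}
Let $d,t,n$ be positive integers and $\eta=(11d)^{-2t}$. There is a $d$-regular $(t,\eta)$-thin bipartite multigraph with $n$ vertices on each side.
\end{lemma}

\begin{proof}
Take the union of $d$ independent, uniformly random perfect matchings. Fix a set $S$ of size $s$, where $1\le s\le\eta n$, and let $m$ be the least integer greater than $(1+1/t)s$. There are at most $ds$ pairs consisting of an inner vertex of $S$ and one of the matchings. Any $m$ given pairs all lead into $S$ with probability at most $(s/n)^m$. Since $m\ge s$ and $eds/n\le1$, the set $S$ spans at least $m$ edges with probability at most
$$\binom{ds}{m}\Big(\frac sn\Big)^m\le\Big(\frac{eds}{n}\Big)^m\le\Big(\frac{eds}{n}\Big)^{(1+1/t)s}.$$
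There are at most $(2en/s)^s$ sets of size $s$. So the graph fails to be thin with probability at most
$$\sum_{s\ge1}\big(2e(ed)^2\eta^{1/t}\big)^s=\sum_{s\ge1}\Big(\frac{2e^3}{121}\Big)^s<\sum_{s\geq 1}3^{-s}<1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sparse}]
Find the graphs of Lemma~\ref{thin} for $n=1,\dots,\Delta$ by exhaustive search. This takes constant time. Form any twisted product of ${\bf B}$ with copies of these graphs, and apply Lemma~\ref{decode}.
\end{proof}

\section{CSP vs set packing}

We start from the hardness of Label Cover. It follows from the PCP theorem \cite{AS,ALMSS}, in its bounded occurrence form \cite{PY,Fe}, and from Raz's parallel repetition theorem \cite{Raz}.

\begin{theorem}\label{LC}
There is a constant $\gamma$ such that for every $0<s\le\frac12$ there is a $\Delta$ with the following property. For $2$-partite instances with degree at most $\Delta$ and alphabet size at most $s^{-\gamma}$, it is NP-hard to distinguish value $1$ from value at most $s$.
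\end{theorem}

\begin{lemma}\label{ternary}
For every positive integer $t$ there is an integer $g$ such that the following holds for all $d\ge2$. For $3$-partite $d$-regular instances with alphabet size at most $d^g$, it is NP-hard to distinguish value $1$ from value at most $(3+4/t)/d$.
\end{lemma}

\begin{proof}
Use Theorem~\ref{LC} with $1/s=4td(11d)^{4t}$, and then Theorem~\ref{sparse}. The new alphabet has size at most $s^{-2\gamma}$. This is at most $d^g$ for some $g$ depending only on $t$.
\end{proof}

The \emph{conflict graph} \cite{FGLSS} of an instance has a vertex $(c,\tau)$ for every constraint $c$ and every tuple $\tau$ allowed by $c$. Two vertices are adjacent if they give different values to a common variable. The following observation is used in \cite{DFRR,LM} for $r=2$.

\begin{lemma}\label{conflict}
Let ${\bf C}$ have degree at most $d$ and $M$ constraints, each on $r$ variables. Its conflict graph has independence number $\val({\bf C})M$, and it is $(k+1)$-claw-free for every $k\ge r(d-1)+1$.
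\end{lemma}

\begin{proof}
The vertices of one constraint form a clique, and a set of vertices is independent if and only if its members agree with one assignment. This gives the first claim. The set $N[(c,\tau)]$ is covered by the cliques of $c$ and of the at most $r(d-1)$ other constraints meeting $c$. This gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hard}]
We begin with (2). Let $d=\lceil k/3\rceil$, so $3(d-1)+1\le k$. Choose $t$ with $d/(3+4/t)>\rho$, and apply Lemmas~\ref{ternary} and \ref{conflict}.

For (1) we represent the conflict graph by lines of affine planes, following \cite{LST}. Let $g$ be given by Lemma~\ref{ternary} for $t=1$. Let $k\ge6g$, and let $d$ be the largest power of two with $3gd\le k$. Consider an instance ${\bf C}$ as in that lemma, with $M$ constraints and $3M/d$ variables. View its alphabet as a subset of $\F_d^g$. For every variable $y$, number the constraints $c$ containing $y$ by distinct elements $i(y,c)\in\F_d$.

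The hypergraph has the vertices $(y,j,\xi,\zeta)$, where $y$ is a variable, $1\le j\le g$ and $\xi,\zeta\in\F_d$. It also has $k-3gd$ padding vertices for every constraint. This makes $kM$ vertices. For every vertex $(c,\tau)$ of the conflict graph we take an edge. It consists of the padding vertices of $c$ and the vertices
$$\big(y,\ j,\ \xi,\ \tau(y)_j\,\xi+i(y,c)\big)\qquad(y\in c,\ 1\le j\le g,\ \xi\in\F_d).$$
Every edge has $k$ vertices. The hypergraph is $k$-partite: classify $(y,j,\xi,\zeta)$ by $j$, $\xi$ and the class of $y$, and put the padding vertices of each constraint into the remaining classes.

Lines with different slopes meet, and distinct lines with the same slope do not. So two edges meet if they give different values to a common variable. If two different edges do not conflict in this way, then they belong to different constraints and are disjoint. Hence the matchings are the independent sets of the conflict graph.

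If $\val({\bf C})=1$ then there is a matching with $M$ edges, and it is perfect. If $\val({\bf C})\le7/d$ then every matching covers at most a fraction $7/d\le42g/k$ of the vertices. So $K=42g$ works.
\end{proof}

\section{Packing by stars}

Let $G=(V,E)$ be a $(k+1)$-claw-free graph with $n$ vertices and nonnegative rational weights $w_v$. Define $\eps$ and $J$ by
$$1/\eps=\big\lfloor(\tfrac14\ln k)^{1/3}\big\rfloor,\qquad J=2\eps^{-3}.$$
We assume that $k$ is so large that $\eps\le1/20$. Note that $k\ge e^{2J}$ and $e^{-J}\le\eps^22^{-J}$.

Consider the following linear program. Its unknowns are numbers $x_v$ for $v\in V$ and, for every $u\in V$, a probability distribution $\nu_u$ on the independent subsets of $N[u]$. We require that
$$\Pr_{I\sim\nu_u}(a\in I)=x_a\qquad\text{for all }u\in V,\ a\in N[u],$$
and we maximize $\sum_v w_vx_v$. The program has size $n^{O(k)}$. Fix an optimal solution, and let $\Lambda$ be its value. Every independent set of $G$ gives a feasible solution, so its weight is at most $\Lambda$. Also $x(N[u])=\E_{I\sim\nu_u}|I|\le k$ for all $u$.

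The algorithm maintains a vector $z:V\to[0,\infty)$, which is $x/k$ at the start.

\begin{definition}
The \emph{loads} of $z$ are
$$\ell_v=z(N[v]),\qquad \ell_{av}=z(N[a]\cap N[v]).$$
We call $z$ \emph{admissible} if $\ell_v\le1/\eps$ and $z_v\le\eps^22^{-J}x_v$ for every $v\in\supp z$.
\end{definition}

Selecting an independent set $S$ removes $N[S]$. The next lemma is the main step: it bounds the rate at which a vertex is removed together with its neighbors. A large star is selected rarely, so it does little harm to the neighbors of its center. The constant $\frac14$ comes from this saving.

\begin{lemma}\label{stars}
For every admissible $z$ one can compute in polynomial time numbers $q(S)\ge0$, indexed by the nonempty independent sets $S\subseteq\supp z$ of size at most $k$, such that for every $v\in\supp z$
\begin{align}
\sum_{S\ni v}q(S)&=\frac{z_v}{\ell_v+\eps},\label{rate}\\
\sum_{S:\,v\in N[S]}q(S)\,z\big(N[v]\cap N[S]\big)&\le\Big(\frac14+\eps\Big)\ell_v.\label{joint}
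\end{align}
\end{lemma}

\begin{proof}
Put $r_a=z_a/(\ell_a+\eps)^2$. Put $p_a=r_a/x_a$ if $z_a>0$, and $p_a=0$ otherwise. Admissibility gives $2^Jp_a\le1$. We define $q$ as the sum of the following measures, and discard the mass of the empty set.

\emph{Singletons.} Every set $\{a\}$ gets mass $\eps r_a$.

\emph{Stars.} For every center $u\in V$ and every $m\in\{2,4,\dots,2^J\}$ take $z_u/(Jm)$ times the distribution of the following random set. Choose $I$ according to $\nu_u$, and keep every $a\in I$ independently with probability $mp_a$.

All these masses can be computed by going through the pairs $S\subseteq I$. A star with center $u$ and parameter $m$ contains a given $a\in N[u]$ with probability $x_amp_a=mr_a$. So the sets containing $v$ have total mass $\eps r_v+\ell_vr_v$. This is \eqref{rate}.

To prove \eqref{joint} fix $v\in\supp z$. Let $X(S)=z(N[v]\cap N[S])$ if $v\in N[S]$, and let $X(S)=0$ otherwise. We have to bound $\sum_Sq(S)X(S)$. Set
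$$Y(S)=\sum_{a\in S\cap N[v]}\ell_{av},\qquad Z(S)=|S\cap N[v]|\sum_{b\in S\setminus N[v]}\ell_{bv}.$$
Clearly $X\le\ell_v$. We also have $X\le Y+Z$. Indeed, if $v\in N[S]$ then $|S\cap N[v]|\ge1$ and $X(S)\le\sum_{b\in S}\ell_{bv}$.

The stars with center in $N[v]$ have total mass at most $\ell_v/J$. So they contribute at most
\begin{equation}\label{near}
\ell_v^2/J\le\eps\ell_v/2.
\end{equation}

Now consider a star with center $u\notin N[v]$ and parameter $m$, and condition on $I$. Let
$$\lambda(I)=\sum_{a\in I\cap N[v]}p_a,\qquad\mu(I)=\sum_{b\in I\setminus N[v]}p_b\ell_{bv}.$$
The two factors of $Z$ are independent given $I$, so $\E(Z\mid I)=m^2\lambda\mu$. Hence
\begin{equation}\label{split}
\E(X\mid I)\le\E(Y\mid I)+\min\{\ell_v,\,m^2\lambda\mu\}.
\end{equation}

We sum the first term of \eqref{split} over these stars. For $a\in N[v]$ the possible centers form the set $N[a]\setminus N[v]$, and $z(N[a]\setminus N[v])=\ell_a-\ell_{av}$. So the sum is $\sum_{a\in N[v]}r_a\ell_{av}(\ell_a-\ell_{av})$. The singletons contribute $\sum_{a\in N[v]}\eps r_a\ell_{av}$. Together these give
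\begin{equation}\label{main}
\sum_{a\in N[v]}z_a\,\frac{\ell_{av}\,(\ell_a+\eps-\ell_{av})}{(\ell_a+\eps)^2}\le\frac14\sum_{a\in N[v]}z_a=\frac{\ell_v}{4}.
\end{equation}

It remains to sum the second term of \eqref{split}. For $P,Q\ge0$ the sum of $\min\{P/m,Qm\}$ over the powers of two is at most $4\sqrt{PQ}$. This is trivial if $PQ=0$; otherwise split the sum at $\sqrt{P/Q}$ into two geometric series. Therefore
$$\sum_m\frac1m\min\{\ell_v,\,m^2\lambda\mu\}\le4\sqrt{\ell_v\lambda\mu}\le2(\ell_v\lambda+\mu).$$
For every function $\varphi:V\to[0,\infty)$ we have
$$\sum_{u\in V}z_u\,\E_{I\sim\nu_u}\sum_{a\in I}p_a\varphi(a)=\sum_a r_a\ell_a\varphi(a)\le\frac1{4\eps}\sum_az_a\varphi(a),$$
because $(\ell_a+\eps)^2\ge4\eps\ell_a$. We use this for the indicator function of $N[v]$ and for $\varphi(b)=\ell_{bv}$. In the second case admissibility gives
$$\sum_bz_b\ell_{bv}=\sum_{y\in N[v]}z_y\ell_y\le\ell_v/\eps.$$
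So the second term of \eqref{split} contributes at most
\begin{equation}\label{error}
\frac2J\sum_uz_u\,\E_{I\sim\nu_u}(\ell_v\lambda+\mu)\le\frac2J\Big(\frac{\ell_v^2}{4\eps}+\frac{\ell_v}{4\eps^2}\Big)\le\frac{\ell_v}{J\eps^2}=\frac{\eps\ell_v}2.
\end{equation}
Adding \eqref{near}, \eqref{main} and \eqref{error} proves \eqref{joint}.
\end{proof}

Now we describe one step of the algorithm. Let $h=\eps^3/n$ and $\beta=\frac14+2\eps$, and put
$$F(z)=\sum_v\frac{w_vz_v}{\ell_v+\eps},\qquad W(z)=\sum_vw_vz_v.$$

\begin{lemma}\label{step}
Let $z$ be admissible. There is a random independent set $S\subseteq\supp z$ of size at most $k$, and a nonnegative vector $z'$ determined by $S$, such that $z'$ vanishes on $N[S]$, $z'\le e^{2h/\eps^2}z$ and
$$\E\,w(S)=hF(z),\qquad\E\,W(z')=W(z),\qquad\E\,F(z')\ge\frac{F(z)}{1+\beta h}.$$
The possible pairs $(S,z')$ can be listed in polynomial time.
\end{lemma}

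\begin{proof}
Since $z_v\le\ell_v$, \eqref{rate} gives $\sum_Sq(S)\le n$. Choose every nonempty $S$ with probability $hq(S)$, and let $S=\emptyset$ with the remaining probability. Then $\E\,w(S)=hF(z)$ by \eqref{rate}.

For $v,y\in\supp z$ let $\pi_v=\Pr(v\in N[S])$ and $\pi_{vy}=\Pr(v,y\in N[S])$. By \eqref{rate} and \eqref{joint},
$$\pi_v\le\frac{h\ell_v}{\eps}\le\frac h{\eps^2}\le\eps,\qquad\sum_{y\in N[v]\cap\supp z}z_y\pi_{vy}\le h\Big(\frac14+\eps\Big)\ell_v.$$
Set $z'_v=z_v/(1-\pi_v)$ for $v\in\supp z\setminus N[S]$, and $z'_v=0$ elsewhere. Then $z'\le e^{2h/\eps^2}z$ and $\E z'_v=z_v$, so $\E\,W(z')=W(z)$.

Let $v,y\in\supp z$, possibly equal. The probability that neither is in $N[S]$ is
$$1-\pi_v-\pi_y+\pi_{vy}\le(1-\pi_v)(1-\pi_y)+\pi_{vy}.$$
Thus $\E(z'_vz'_y)\le z_vz_y\big(1+\pi_{vy}/(1-\eps)^2\big)$. We sum over $y\in N[v]\cap\supp z$ and use $\frac14+\eps\le\beta(1-\eps)^2$. For the loads $\ell'_v$ of $z'$ we get
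$$\E\big(z'_v(\ell'_v+\eps)\big)\le(1+\beta h)\,z_v(\ell_v+\eps).$$
The Cauchy--Schwarz inequality now gives
$$\E\frac{z'_v}{\ell'_v+\eps}\ge\frac{(\E z'_v)^2}{\E\big(z'_v(\ell'_v+\eps)\big)}\ge\frac{z_v}{(1+\beta h)(\ell_v+\eps)}.$$
Multiply by $w_v$ and sum over $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alg}]
The algorithm makes $L=1/(\eps h)=n\eps^{-4}$ steps. Define $c_0=0$ and $c_i=h+c_{i-1}/(1+\beta h)$. Then
$$c_i=\Big(\frac1\beta+h\Big)\big(1-(1+\beta h)^{-i}\big)\le4.$$
Since $(1+\beta h)^L\ge\beta hL\ge1/(4\eps)$, we have $c_L\ge(1-4\eps)/\beta$. When $i$ steps remain we use the potential
$$\Phi_i(z)=c_iF(z)-4\eps W(z)=\sum_vw_vz_v\Big(\frac{c_i}{\ell_v+\eps}-4\eps\Big).$$
Let $\delta=\eps^2/(4nkL)$. Start with $z=x/k$, and do the following for $i=L,L-1,\dots,1$.
\begin{enumerate}
\item[(a)] Among the pairs of Lemma~\ref{step} choose one that maximizes $w(S)+\Phi_{i-1}(z')$. Add $S$ to the output.
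\item[(b)] Set $z'_v$ to zero simultaneously for all $v$ with $\ell'_v>1/\eps$.
\item[(c)] Round every coordinate down to a multiple of $\delta$. The result is the new $z$.
\end{enumerate}

First we check that $z$ stays admissible. Its loads are at most $1$ at the start. Later they are at most $1/\eps$ on the support by (b). A coordinate grows altogether by a factor at most $e^{2hL/\eps^2}=e^J$. So $z_v\le e^Jx_v/k\le e^{-J}x_v\le\eps^22^{-J}x_v$ throughout.

The output is independent, since every $S$ is an independent subset of the current support and $N[S]$ leaves the support for good. Step (c) keeps the numbers of polynomial length, so the running time is polynomial.

Now we estimate the weight. By Lemma~\ref{step} and the recursion for $c_i$, the expectation of $w(S)+\Phi_{i-1}(z')$ is at least $\Phi_i(z)$. Hence the pair chosen in (a) satisfies
$$w(S)+\Phi_{i-1}(z')\ge\Phi_i(z).$$
Step (b) does not decrease $\Phi_{i-1}$: the deleted terms are nonpositive, and the other loads can only drop. Step (c) does not increase $W$ or any load, and it decreases $F$ by at most $\delta w(V)/\eps$. As $w(V)\le n\Lambda$, it decreases $\Phi_{i-1}$ by at most $4\delta n\Lambda/\eps=\eps\Lambda/(kL)$.

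We add up these inequalities and use $\Phi_0\le0$. The output has weight at least
$$\Phi_L(x/k)-\frac{\eps\Lambda}k\ge\Big(\frac{4(1-4\eps)}{(1+8\eps)(1+\eps)}-5\eps\Big)\frac\Lambda k\ge(4-57\eps)\frac\Lambda k.$$
Since $\Lambda$ is at least the optimum and $\eps=O((\log k)^{-1/3})$, this is the required ratio. For set packing we apply the algorithm to the intersection graph.
\end{proof}

The matching lower bound rests on the following result of Minzer and Zheng \cite{MZ}.

\begin{theorem}\label{MZthm}
Let $\theta>0$ and let $d$ be large enough. Unless $NP\subseteq BPP$, no polynomial time algorithm approximates within the factor $(\frac12-\theta)d$ the value of instances of degree at most $d$ with two variables in each constraint.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{threshold}]
The upper bound is Theorem~\ref{alg}. For the lower bound take $d=\lceil k/2\rceil$ in Theorem~\ref{MZthm}. By Lemma~\ref{conflict} the conflict graphs of these instances are $(k+1)$-claw-free, and approximating their independence number approximates the value within the same factor. So no ratio $(\frac14-\frac\theta2)k$ is possible for large $k$, even without weights.
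\end{proof}

\end{document}
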